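\documentclass[a4paper]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\Zaim}{Z^{\rm aim}}
\newcommand{\Zimp}{Z^{\rm imp}}
\newcommand{\Zrad}{Z^{\rm rad}}
\newcommand{\Zang}{Z^{\rm ang}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\title{On the existence of non--collision singularities\\ in $n$--body type problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent For every $\alpha\in(0,2)$ other than the Newtonian exponent $\alpha=1$, we construct solutions of the planar $n$--body problem with potential of degree $-\alpha$ which escape to infinity in finite time without colliding. They exist for every $n\ge5$, and for every $n\ge4$ if $\alpha>1$, on an open set of masses and at every energy. Together with the known Newtonian examples, this shows that Painlev\'e's conjecture holds for an attracting power law exactly when the force is weak. Only the leading term of the singularity matters, so quasi--homogeneous, screened and finite range potentials are included. The proof is topological and needs no estimate on the derivatives of the flow.
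\end{abstract}

\noindent 2020 {\it Mathematics Subject Classification.} 70F10, 70F16, 37N05.

%===========================
\section{Introduction}
%===========================

Point masses interacting in pairs move according to
\begin{equation}\label{eq:intro}
m_i\ddot x_i=\frac{\partial U}{\partial x_i},\qquad
U=\sum_{i<k}m_im_kf(|x_i-x_k|),\qquad i=1,\dots,n,
\end{equation}
where $f$ blows up at the origin. The model case is $f(r)=r^{-\alpha}/\alpha$. The force is called \emph{weak} if $0<\alpha<2$, and $\alpha=1$ is Newton's law. A solution can cease to exist because it converges to a collision, or because it has no limit at all. By Von Zeipel's Theorem \cite{zeipel,sperling}, the second alternative forces the system to become unbounded in finite time. Barutello, Ferrario and Terracini \cite[Section 4]{BFT} extended this theorem, together with Sundman's asymptotics, to a class containing the weak homogeneous and quasi--homogeneous potentials: on a finite interval a \emph{bounded} solution has finitely many singularities, all of them collisions. Whether unbounded solutions exist is Painlev\'e's problem \cite{painleve} for these forces.

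For $\alpha=1$ the answer is known. Mather and McGehee \cite{MM} found unbounded collinear solutions with infinitely many binary collisions. Collisionless ones were constructed by Xia \cite{xia} for five bodies in space, by Gerver \cite{gerver91} for many bodies in the plane, and by Xue \cite{xue} and Gerver, Huang and Xue \cite{GHX} for four bodies in the plane.

Much of the surrounding theory has been developed for all $\alpha\in(0,2)$. Collisions are improbable \cite{FK}; non--collision singularities are impossible for three bodies and improbable for four (see \cite{quaschner} and the references there). Yet we know of no exponent $\alpha\ne1$ for which a non--collision singularity has been shown to exist. The Newtonian constructions rely on two properties of Kepler motion: bounded orbits are closed, and a near collision reverses the relative velocity. Both fail when $\alpha\ne1$. Orbits precess, and a near collision turns the relative velocity by $\pm\pi\alpha/(2-\alpha)$, so that binary collisions are in general not regularizable \cite{mcgehee81}. For small $\alpha$ no two--body encounter comes close to sending a particle back.

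Our main result, Theorem~\ref{thm:main}, has three parts.
\begin{enumerate}
\item Non--collision singularities exist for \emph{every} non--Newtonian weak force. Five bodies in the plane suffice, however small $\alpha$ is.
\item Four bodies, the least possible number, suffice when $1<\alpha<2$.
\item The conclusion depends only on the leading term of the force at the origin, and holds on an open set of masses and at every energy.
\end{enumerate}
In particular, the boundedness assumption in \cite{BFT} cannot be removed for any weak power law.

The solutions consist of two heavy suns and two or three light planets. One planet, the messenger, travels from one sun to the other. There it meets a satellite, deep in the potential well, where a slight deflection is enough to exchange their roles: the messenger is captured, and the satellite is ejected in the direction from which the messenger came. The precession of the satellite is what makes the construction work. It turns the orientation of the orbit into a second fast phase, and then there are as many controls as conditions to satisfy.

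Several ideas come from earlier work. The use of a shuttling body, timed by the phase of a binary, goes back to \cite{MM,gerver91}. Extracting energy from close encounters of two light bodies near a heavy one is due to Gerver \cite{gerver03}, and was made rigorous in the Newtonian case in \cite{XD,xue}. Treating such encounters as elastic collisions is the idea behind Poincar\'e's solutions of the second species (see \cite{BM}). Replacing hyperbolicity estimates by sign conditions is in the spirit of covering relations \cite{ZG}. What we add is the exchange of Section~\ref{sec:model}, which reverses the messenger for all $\alpha\neq1$, and the use of precession to close the argument.

The sections are arranged as follows.

\tableofcontents

%===========================
\section{Singularities of weak--force systems}
%===========================
\subsection{Assumptions and main result}

We write \eqref{eq:intro} as
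\begin{equation}\label{eq:DS}
\ddot x_i=\sum_{k\ne i}m_kG(x_k-x_i),\qquad G(z)=F(|z|)\frac z{|z|},\qquad x_i\in\RR^2,
\end{equation}
with $f(r)=\int_r^1F$. The total energy is $\frac12\sum m_i|\dot x_i|^2-U$. We assume that, for some $\alpha\in(0,2)$,
\begin{itemize}
\item[(F1)] $F\in\mathcal C^1(0,+\infty)$ and $r^{1+\alpha}F(r)\to1$ as $r\to0$;
\item[(F2)] $r^{2+\alpha}F'(r)$ is bounded on $(0,1]$, while $F$ and $F'$ are bounded on $[1,+\infty)$.
\end{itemize}

\begin{definition}
A solution of \eqref{eq:DS} has a \emph{non--collision singularity} at $t^*<+\infty$ if it is free of collisions on an interval $[\bar t,t^*)$ and its moment of inertia tends to $+\infty$ as $t\to t^*$.
\end{definition}

\begin{theorem}\label{thm:main}
Assume {\rm(F1)} and {\rm(F2)} with $\alpha\ne1$. Let $q=3$; if $\alpha>1$, the value $q=2$ is also allowed. Let $n\ge q+2$ and $\bar m>1$. Then there is $\delta>0$ with the following property. If $q$ of the masses lie in $[\mu,(1+\delta)\mu]$ for some $\mu\in(0,\delta]$, and the others lie in $[1/\bar m,\bar m]$, then for every $h\in\RR$ the system \eqref{eq:DS} has a solution of energy $h$ with a non--collision singularity.
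\end{theorem}

\begin{corollary}
Let $f(r)=r^{-\alpha}/\alpha$ with $\alpha>0$. Non--collision singularities exist for some number of bodies and some masses if and only if $\alpha<2$. In that case they occur in the plane with at most five bodies, and with four if $\alpha\ge1$.
\end{corollary}

\begin{proof}
For $\alpha\ge2$, the Lagrange--Jacobi identity $\ddot I=4h+(4-2\alpha)U\le4h$ bounds the moment of inertia $I$ on finite intervals. For $\alpha=1$, Xue \cite{xue} proved that the planar four--body problem has non--collision singularities for suitable masses. The other cases follow from Theorem~\ref{thm:main}.
\end{proof}

\subsection{The central problem}

Put $W(r)=r^{-\alpha}/\alpha$. We call
\begin{equation}\label{eq:central}
\ddot y=-y/|y|^{2+\alpha}
\end{equation}
the \emph{central problem}. A solution with energy $E=\frac12|\dot y|^2-W(|y|)$ and angular momentum $\ell=y\wedge\dot y$ has, at distance $r$, the radial speed
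\[
R(E,\ell,r)=\big(2E+2W(r)-\ell^2/r^2\big)^{1/2}.
\]
For unbounded orbits we write $H,g$ in place of $E,\ell$. When $H>0$ and $g>0$, we denote by $\Psi(H,g)$ the total increase of the polar angle. Set $\chi=\pi\alpha/(2-\alpha)$.

\begin{lemma}\label{le:scatt}
The function $\Psi$ is continuous, and $\Psi(H,\cdot)$ decreases strictly from $\pi+\chi$ to $\pi$. Hence, for $w>0$ and $0<|\theta|<\chi$, there is a unique $\beta(w,\theta)\ne0$ such that the velocity of a solution with speed $w$ at infinity and angular momentum $\beta$ turns through the total angle $\theta$. The function $\beta$ is continuous.
\end{lemma}

\begin{proof}
Let $r_0$ be the pericentre distance. As $r_0$ runs over $(0,+\infty)$, the quantity $g^2=2r_0^2(H+W(r_0))$ increases from $0$ to $+\infty$, and $b=W(r_0)/(H+W(r_0))$ decreases from $1$ to $0$. The substitution $v=r_0/r$ gives
\[
\Psi=2\int_0^1\big(1-v^2-b(1-v^\alpha)\big)^{-1/2}dv .
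\]
This is strictly increasing in $b$. It equals $\pi$ at $b=0$ and $2\pi/(2-\alpha)=\pi+\chi$ at $b=1$. The velocity turns through $\Psi-\pi$, in the sense given by the sign of the angular momentum.
\end{proof}

Consider now a non--circular orbit with $E<0$ and $\ell>0$. The quantity $\eta=\ell|E|^{1/\alpha-1/2}$ is invariant under scaling. The radial period, and the increase of the polar angle in one period, therefore have the form
\begin{equation}\label{eq:period}
P=|E|^{-1/\alpha-1/2}P_0(\eta),\qquad \Phi=\Phi(\eta),
\end{equation}
with $P_0$ and $\Phi$ analytic. The angle $\Phi$ tends to $2\pi/(2-\alpha)$ in the radial limit and to $2\pi/\sqrt{2-\alpha}$ in the circular limit (see \cite[\S8]{arnold}). Thus
\begin{equation}\label{eq:bertrand}
\text{if $\alpha\ne1$, then $\Phi$ is constant on no interval.}
\end{equation}
A state on such an orbit is determined by its \emph{elements} $(E,\ell)$, or equivalently $(E,\eta)$, and its \emph{phases} $(u,\varphi)\in\RR/\mathbb Z\times\RR/2\pi\mathbb Z$. Here $u$ is the time since the last pericentre divided by $P$, and $\varphi$ is the polar angle. These are continuous coordinates.

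%===========================
\section{Exchange of two planets}\label{sec:model}
%===========================

In this section two planets of equal and negligible mass move according to \eqref{eq:central} and collide elastically at distance $\rho$ from the origin. Planet 1 arrives from infinity with energy and angular momentum $(H,g)$, and leaves on a bounded orbit with elements $(E',\ell')$. Planet 2 arrives on a bounded orbit with elements $(E,\ell)$, and escapes with
\[
H'=H+E-E',\qquad g'=g+\ell-\ell'.
\]
Let $\sigma=1$ if $\alpha<1$ and $\sigma=-1$ if $\alpha>1$. In radial and tangential components, the velocities before and after the collision will be
\[
\begin{aligned}
v_1&=\big(\sigma R(H,g,\rho),\,g/\rho\big),& v_2&=\big(-\sigma R(E,\ell,\rho),\,\ell/\rho\big),\\
v_1'&=\big(\sigma R(E',\ell',\rho),\,\ell'/\rho\big),& v_2'&=\big(-\sigma R(H',g',\rho),\,g'/\rho\big).
\end{aligned}
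\]
The polar angle swept by planet 1 before the collision is
\[
S(H,g,\rho)=\int_\rho^\infty\frac{g\,dr}{r^2R(H,g,r)}\quad(\alpha>1),\qquad
S(H,g,\rho)=\Psi(H,g)-\int_\rho^\infty\frac{g\,dr}{r^2R(H,g,r)}\quad(\alpha<1).
\]
By reversibility, planet 2 sweeps $S(H',g',\rho)$ after the collision. So if planet 1 comes from the polar angle $0$, planet 2 escapes with polar angle
\[
\vartheta=S(H,g,\rho)+S(H',g',\rho)-2\pi .
\]

\begin{proposition}\label{prop:model}
Let $\alpha\ne1$ and $q\in\{2,3\}$. There are $\eps>0$, an interval $[\rho_-,\rho_+]$ and a compact neighborhood $\cN$ of $(H_*,-\eps,1,-\eps,1)$, where $H_*=(q-1)\eps$, with the following property. For $(H,E,\ell,E',\ell')\in\cN$ and $\rho\in[\rho_-,\rho_+]$ one can choose $g$, continuously in these data, so that $H,H',g,g'$ are positive and:
\begin{itemize}
\item[(a)] $v_1+v_2=v_1'+v_2'$, and $v_1'-v_2'$ is obtained by rotating $v_1-v_2$ through an angle $\theta$ with $0<|\theta|<\chi$;
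\item[(b)] the four radial components are nonzero, and $v_2\wedge v_1$ is nonzero and of constant sign;
\item[(c)] the two planets do not meet at any other time, before or after the collision;
\item[(d)] $S(H,g,\rho)$ and $S(H',g',\rho)$ differ from $\pi$ by less than $1/4$, and $\vartheta$ has one strict sign for all data with $\rho=\rho_-$ and the opposite one for all data with $\rho=\rho_+$.
\end{itemize}
\end{proposition}

\begin{proof}
{\em Step 1. The parabolic limit.} For $\rho$ larger than the pericentre distance of the orbit with $H=0$ and $g=1$, define $\psi\in(0,\pi/2)$ by $\sin\psi=\sqrt{\alpha/2}\,\rho^{\alpha/2-1}$. Changing variable from $r$ to this angle, we find
\begin{equation}\label{eq:parab}
\int_\rho^\infty\frac{dr}{r^2R(0,1,r)}=\frac{2\psi}{2-\alpha}.
\end{equation}
So the parabolic value of $S$ is $S_0=2\psi/(2-\alpha)$ if $\alpha>1$, and $S_0=(2\pi-2\psi)/(2-\alpha)$ if $\alpha<1$. It is strictly monotone in $\rho$. It equals $\pi$ when $\psi=\pi(2-\alpha)/2$, respectively $\psi=\pi\alpha/2$, and both values lie in $(0,\pi/2)$. Fix an interval $[\rho_-,\rho_+]$ around this point on which $|S_0-\pi|<1/8$. If $\alpha<1$, we take it so short that moreover
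\begin{equation}\label{eq:gap}
0<S_0-\frac{2\psi}{2-\alpha}<2\pi\quad\text{on }[\rho_-,\rho_+].
\end{equation}
This is possible because the middle term equals $\pi-\chi\in(0,\pi)$ where $S_0=\pi$.

\medskip
{\em Step 2. Symmetric data.} Take $H=H_*$, $E=E'=-\eps$, $\ell=\ell'=1$ and $g^2=1+2q\eps\rho^2$. Write $R_1(r)=R(H_*,g,r)$ and $R_2(r)=R(-\eps,1,r)$. Then
\begin{equation}\label{eq:faster}
R_1(r)^2-R_2(r)^2=2q\eps\,(1-\rho^2/r^2).
\end{equation}
Hence the four radial speeds at $\rho$ have a common value $R$, which stays away from zero as $\eps\to0$. We get $v_1+v_2=v_1'+v_2'$ and
\[
v_1-v_2=\big(2\sigma R,(g-1)/\rho\big),\qquad v_1'-v_2'=\big(2\sigma R,-(g-1)/\rho\big),\qquad
v_2\wedge v_1=-\sigma R\,(g+1)/\rho .
\]
Thus $\theta$ is nonzero and $O(\eps)$. Also $S\to S_0$ uniformly as $\eps\to0$. This proves (a), (b) and (d) for small $\eps$.

\medskip
{\em Step 3. No other meeting.} For symmetric data, the motion after the collision is the mirror image of the motion before it, with time reversed and labels exchanged. So it is enough to follow the two incoming orbits backwards in time.

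If $\alpha>1$, planet 1 then moves outwards and planet 2 starts inwards. By \eqref{eq:faster}, planet 1 has the larger radial speed at every $r>\rho$. Therefore planet 2 never reaches the distance of planet 1.

If $\alpha<1$, planet 2 moves outwards up to its apocentre distance $r_a$, where $W(r_a)\sim\eps$. Planet 1 spends a bounded time in $\{r<\rho\}$ and then moves outwards. We have $R_1>R_2$ on $(\rho,r_a)$, and on $[r_a/2,r_a)$ the ratio $R_1/R_2$ is bounded away from $1$. Hence
\[
\int_\rho^{r_a}\Big(\frac1{R_2}-\frac1{R_1}\Big)dr\to+\infty\qquad\text{as }\eps\to0 .
\]
So planet 1 reaches $r_a$ first, and a meeting could only occur at some $r\in(\rho,r_a)$ on these two outward legs. There the polar angles differ by
\[
S-\int_\rho^r\frac{dr'}{r'^2R_2}-\int_r^\infty\frac{g\,dr'}{r'^2R_1}.
\]
For $K$ large and $K\le r'\le r_a$ we have $R_2(r')^2\ge W(r')-W(r_a)$. The parts of both integrals with $r'\ge K$ are therefore $O(K^{\alpha/2-1})$, uniformly in $\eps$. By \eqref{eq:parab}, the difference of the angles converges, uniformly in $r$ and $\rho$, to the quantity in \eqref{eq:gap}. So (c) holds for small $\eps$. We fix such an $\eps$.

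\medskip
{\em Step 4. Nearby data.} Energy and tangential momentum are conserved by the definition of $H'$ and $g'$. Radial momentum is conserved if
\[
R(H,g,\rho)+R(H',g+\ell-\ell',\rho)=R(E,\ell,\rho)+R(E',\ell',\rho).
\]
The left side has negative derivative in $g$. So this equation defines $g$ continuously near the symmetric data, and then $|v_1'-v_2'|=|v_1-v_2|$. The strict inequalities in (a), (b) and (d) persist. So does (c): the relative velocities at the collision are nonzero, and outside a bounded time interval the unbounded orbit lies beyond the apocentre of the bounded one.
\end{proof}

%===========================
\section{Broken solutions}
%===========================

We call \emph{planets} the $q$ light bodies, \emph{suns} two of the others, and \emph{spectators} the remaining ones. In every interaction involving a spectator, we replace $f$ by a $\mathcal C^2$ function which equals $f$ on $[1,+\infty)$ and is constant near $0$. These forces are then bounded and globally Lipschitz. Lemma~\ref{le:spect} will show that the change is never felt.

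We are going to define a motion which solves the equations except for a few jumps at each of infinitely many \emph{stages}. The jumps depend on controls, which will be chosen in Section~\ref{sec:exist} so that the jumps disappear.

\subsection{Controls and scales}

Stage $j\ge1$ takes place at the first sun if $j$ is odd, and at the second if $j$ is even. During the stage we call this sun $A$ and the other one $B$. One planet is the \emph{messenger}, and the others are \emph{satellites}. If $q=3$ each sun has a satellite; if $q=2$ only the first has one. A stage is an \emph{exchange} if $A$ has a satellite, and a \emph{reflection} otherwise.

If $q=2$, then $\alpha>1$ and $\chi>\pi$. By Lemma~\ref{le:scatt} there are $g_-<g_+$ such that, for all $H$ near $H_*$,
\begin{equation}\label{eq:mirror}
2\pi-\tfrac12<\Psi(H,g_+)<2\pi<\Psi(H,g_-)<2\pi+\tfrac12 .
\end{equation}

Let $\eta_*$ be the value of $\eta$ for $(E,\ell)=(-\eps,1)$, and let
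\[
\mathcal W_a=\{(E,\eta):\ |E+\eps|\le a\eps,\ |\eta-\eta_*|\le a\}.
\]
Fix $a>0$ so small that the following holds. If $(E,\ell)$ and $(E',\ell')$ correspond to points of $\mathcal W_{3a}$, and $|H-H_*|\le3aH_*$, then $(H,E,\ell,E',\ell')$ is interior to $\cN$ and, for $q=2$, \eqref{eq:mirror} holds. By \eqref{eq:bertrand}, we can then choose $\eta_-<\eta_+$ within $a$ of $\eta_*$ so that
\begin{equation}\label{eq:windows}
\Phi(\eta_-)\ne\Phi(\eta_+),\qquad
(1-a)^{1/\alpha}<\frac{P_0(\eta)}{P_0(\eta_*)}<(1+a)^{1/\alpha}\quad\text{on }[\eta_-,\eta_+].
\end{equation}

Let $D$ be a large parameter. The controls of an exchange stage are
\[
(E_j,\eta_j,\rho_j,\tau_j)\in[-(1+a)\eps,-(1-a)\eps]\times[\eta_-,\eta_+]\times[\rho_-,\rho_+]\times[-1/D,1/D],
\]
and $\ell_j$ is the angular momentum corresponding to $(E_j,\eta_j)$. The only control of a reflection stage is $g_j\in[g_-,g_+]$, and for such a stage we put $E_j=0$. We also put $E_0=-\eps$ if $q=3$, and $E_0=0$ if $q=2$.

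Let $\gamma=1+\mu^{1/4}$, and let $N$ be large. If $L_j$ is the distance between the suns at the start of stage $j$, we define
\begin{equation}\label{eq:units}
V_j=\Big(\frac{N\gamma^j}{L_j}\Big)^{\alpha/2},\qquad
\lambda_j=\Big(\frac{m_A}{V_j^2}\Big)^{1/\alpha},\qquad
\Lambda_j=\frac{L_j}{\lambda_j}=\frac{N\gamma^j}{m_A^{1/\alpha}} .
\end{equation}
Note that $\Lambda_j$ does not depend on the controls. During stage $j$ we measure velocities in units of $V_j$, lengths in units of $\lambda_j$ and times in units of $\lambda_j/V_j$, unless these symbols appear explicitly. The horizontal axis points from $A$ to $B$ at the start of the stage. In these units, $A$ gives a body at relative position $y$ the acceleration $-G_\lambda(y)$, where $\lambda=\lambda_j$ and $G_\lambda(y)=\lambda^{1+\alpha}G(\lambda y)$. By (F1) and (F2),
\begin{equation}\label{eq:force}
|G_\lambda(y)|\le C(|y|^{-1-\alpha}+\lambda^{1+\alpha}),\qquad
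|\nabla G_\lambda(y)|\le C(|y|^{-2-\alpha}+\lambda^{2+\alpha}).
\end{equation}
The fields of the spectators satisfy \eqref{eq:force} without the singular terms. As $\lambda\to0$, we have $G_\lambda(y)\to y/|y|^{2+\alpha}$ and $\lambda^\alpha f(\lambda r)\to W(r)$ locally uniformly.

The elements and phases of a satellite are those of its state relative to its own sun, regarded as a state of \eqref{eq:central}. For the satellite of $B$ we use the length unit $(m_B/V_j^2)^{1/\alpha}$. The angle $\varphi$ is measured from the current direction of the other sun. The phases do not depend on the units.

The following conditions will hold at the start of stage $j$.
\begin{itemize}
\item[(A1)] $(1+\mu^{1/2})^{-j}\le L_j\le(1+\mu^{1/2})^j$, and the speeds of the suns are at most $\mu^{2/3}V_j$.
\item[(A2)] The satellite of $B$ has elements in $\mathcal W_{2a}$, and that of $A$ has elements in $\mathcal W_{3a}$.
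\item[(A3)] The messenger lies on the circle $\mathcal C_j$ of centre $B$ and radius $(1-D/\Lambda_j)L_j$. Its velocity relative to $A$ makes an angle $o(1)$ with its position relative to $B$, and an angle at most $1$ with the direction from $B$ to $A$. Its modulus is $\sqrt{2H}+o(1)$, where $-H$ is the sum of the energies of the satellites.
\end{itemize}

Under (A1), $V_j$ and $\Lambda_j$ grow at an exponential rate of order $\mu^{1/4}$, while $L_j$ varies at a rate at most $\mu^{1/2}$. For small $\mu$ we can therefore choose $N$ so large that, whatever the $L_j$ in (A1),
\begin{equation}\label{eq:scale}
(1+|h|)\sum_{j\ge1}(j+1)(1+\mu^{1/2})^{2j}\big(\Lambda_j^{-\alpha}+\Lambda_j^{-1}+V_j^{-1}\big)\le\mu^2 .
\end{equation}
In particular $\lambda_j^\alpha(1+L_j)\le C\mu^2$.

\medskip
\noindent{\it Conventions.} We write $o(1)$ for a quantity whose supremum over all stages, controls and permitted masses tends to zero when first $\delta\to0$ and then $D\to+\infty$. We write $o_\delta(1)$ if it tends to zero with $\delta$ for each fixed $D$. Positive constants $c,C$ do not depend on $D$, $\delta$ or $j$, while $C_D$ may depend on $D$.

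\subsection{Definition of a stage}

Initially the suns are at rest at $(\pm\frac12,0)$, and the spectators are at rest at $(0,3),(0,6),\dots$ The satellites have elements $(-\eps,\eta_*)$. The messenger is at the point of $\mathcal C_1$ nearest to $A$, and heads for $A$ with speed $\sqrt{2H_*}$.

At the start of stage $j$, let $(E,\ell)$ be the elements of the satellite of $A$, and let $\bar E$ be the energy of the satellite of $B$. A missing satellite has energy $0$. Put $H=-(E+\bar E)$. In an exchange, let $g,\theta,v_i,v_i'$ and $\vartheta_j=\vartheta$ be given by Proposition~\ref{prop:model} for the data $(H,E,\ell,E_j,\ell_j)$ and $\rho_j$. In a reflection, let $g=g_j$ and $\vartheta_j=\Psi(H,g_j)-2\pi$. In both cases $|\vartheta_j|<1/2$.

The stage has five steps. Steps 3 and 4 are omitted in a reflection.

\medskip
\noindent{\em Step 1 (aim).} Let $y$ and $w=-|w|(\cos\omega,\sin\omega)$ be the position and velocity of the messenger relative to $A$. Set
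\[
\Zaim_j=\frac1{\Lambda_j}\Big(y\wedge\frac w{|w|}-\frac g{\sqrt{2H}}\Big).
\]
Turn $w$ so that $\sin\omega$ is replaced by $\sin\omega+\Zaim_j$, keeping $\cos\omega>0$. Then move the messenger to the point of $\mathcal C_j$ where $w$ points outwards and $y\wedge w/|w|=g/\sqrt{2H}$. If $\Zaim_j=0$, nothing changes.

\medskip
\noindent{\em Step 2 (energy).} Multiply $w$ by the positive factor for which the total energy is $h$ and $|w|\ge\sqrt H$.

\medskip
\noindent{\em Step 3 (phases).} Let $y_1(t)$ be the solution of \eqref{eq:central} through the present state of the messenger. Let $t_0$ be the time at which $|y_1|=\rho_j$ with radial velocity of sign $\sigma$. Let $y_2(t)$ be the solution with elements $(E,\ell)$ which passes through $y_1(t_0)$ at time $t_0+\tau_j$, with radial velocity of sign $-\sigma$. Replace the state of the satellite of $A$ by the present state of $y_2$.

This changes the phases of the satellite from $(u,\varphi)$ to $(u^*,\varphi^*)$. We lift the new phases to $\RR^2$ by following $y_2$ backwards from time $t_0+\tau_j$, where we take them in $(0,1)\times(0,2\pi)$. For $j\ge3$, we lift the old phases by following the satellite from the end of the close encounter of stage $j-2$, where again we take them in $(0,1)\times(0,2\pi)$. Both normalizations are continuous by Proposition~\ref{prop:model}(b),(d). Define
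\[
Q_*=\frac{2\,\eps^{1/\alpha+1/2}}{P_0(\eta_*)\sqrt{2H_*}},\qquad
\Phi_*=\frac{\Phi(\eta_-)+\Phi(\eta_+)}2,\qquad
k_j=\lfloor Q_*\Lambda_j\rfloor,\qquad l_j=\Big\lfloor\frac{\Phi_*k_j}{2\pi}\Big\rfloor,
\]
and, for $j\ge3$,
\[
\Zrad_j=\frac{u-u^*-k_j}{\Lambda_j},\qquad
\Zang_j=\frac{\varphi-\varphi^*}{u-u^*}-\frac{2\pi l_j}{k_j}.
\]
If both vanish, then $u-u^*=k_j$ and $\varphi-\varphi^*=2\pi l_j$, and nothing changes.

\medskip
\noindent{\em Step 4 (impact).} Let $z$ be the position of the messenger relative to the satellite. Let $m,m'$ be their masses, and put $s=((m+m')/m_A)^{1/\alpha}$. Let $e$ be the unit vector in the direction of $\dot y_1(t_0)-\dot y_2(t_0+\tau_j)$. Let the system move until the first time after $t_0-t_1$ at which $z\cdot e=-\sqrt s$; here $t_1$ is a small constant, fixed in Lemma~\ref{le:enc}. Set
\[
\Zimp_j=z\wedge\dot z-s\,\beta(|v_1-v_2|,\theta).
\]
Translate the messenger orthogonally to $e$ so as to make this expression vanish. If $\Zimp_j=0$, nothing changes.

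\medskip
\noindent{\em Step 5 (flight).} Let the system move. In an exchange, the \emph{close encounter} ends when $|z|=\sqrt s$ with $z\cdot\dot z>0$, and at that moment the two planets swap names. The \emph{flight} begins when the outgoing messenger is at distance $D$ from $A$. The stage ends when its distance from $A$ is $1-D/\Lambda_{j+1}$ times the distance between the suns.

\subsection{Estimates along a stage}

We assume that the first $j-1$ stages are defined, that stage $i$ lasted at most $CL_i/V_i$ for each $i<j$, and that (A1)--(A3) have held at the start of every stage up to the $j$th. By \eqref{eq:scale}, the elapsed physical time is $O(\mu^2)$. So the spectators have barely moved, and all bodies lie within $C(j+1)(1+\mu^{1/2})^j$ of the origin in physical units.

\begin{lemma}\label{le:entry}
Steps 1 and 2 are well defined, and $\Zaim_j=-\sin\omega+o(1)$. After these steps the messenger is at distance $D(1+o(1))$ from $A$. The solution of \eqref{eq:central} through its state has energy $H+o(1)$ and angular momentum $g+o(1)$, and it comes from the polar angle $o(1)$.
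\end{lemma}

\begin{proof}
Write $y$ as $(\Lambda_j,0)$ plus the position relative to $B$. Then (A3) gives
\[
y\wedge w/|w|=-\Lambda_j(\sin\omega+o(1)).
\]
This proves the formula for $\Zaim_j$, and shows that the new direction is horizontal up to $o(1)$. The new line of motion passes at bounded distance from $A$. It therefore leaves $\mathcal C_j$ at distance $D(1+o(1))$ from $A$ and at polar angle $o(1)$.

Divide the total energy by $\mu V_j^2$. The kinetic energy of the suns contributes $O(\mu^{1/3})$, by (A1). The interactions between planets contribute $O(\mu)$. The interactions between the two distant groups, the terms involving spectators, and $h$ itself contribute $o_\delta(1)$, by \eqref{eq:scale} and the bound $|f(r)|\le C(r^{-\alpha}+r)$. The condition in Step 2 therefore reads
\[
\tfrac12|w|^2-W(|y|)+E+\bar E=o(1).
\]
The total energy is strictly increasing in $|w|$ for $|w|\ge\sqrt H$. So there is a unique solution, and $|w|=\sqrt{2H}+o(1)$. The remaining statements follow.
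\end{proof}

\begin{lemma}\label{le:enc}
The motion is defined and free of collisions up to the beginning of the flight, which occurs after a time $O(D)$. At that moment the position of the messenger relative to $A$ has polar angle $\vartheta_j+o(1)$, and its relative velocity is
\begin{equation}\label{eq:exit}
\sqrt{2|\bar E+E_j|}\,(\cos\vartheta_j,\sin\vartheta_j)+o(1).
\end{equation}
The velocities of the suns have changed by at most $C_D\mu$, and the elements of the satellite of $B$ by $o_\delta(1)$. In an exchange, the new satellite has elements $(E_j,\eta_j)+o(1)$, and
\begin{equation}\label{eq:imp}
D\,\Zimp_j=D\tau_j\;v_2\wedge v_1+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Consider a planet whose distance from $A$ is between $c$ and $CD$. Apart from the pull of the other planet near $A$, its acceleration relative to $A$ is that of \eqref{eq:central} up to $o_\delta(1)$. This follows from \eqref{eq:force} and \eqref{eq:scale}. The same holds for the satellite of $B$, relative to $B$, and the suns have accelerations $O(\mu)$. On time intervals of length $O(D)$, continuous dependence now gives the statements about the suns and the satellite of $B$. Together with Lemma~\ref{le:entry}, it also settles the case of a reflection, where $H=|\bar E+E_j|$. We turn to an exchange.

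\medskip
{\em The approach.} By Lemma~\ref{le:entry}, $y_1$ and $y_2$ have the data of Proposition~\ref{prop:model}, up to errors $o(1)$ and a rotation through $o(1)$. By (b) and (c) of that proposition, there are constants $t_1,c>0$ such that
\[
|y_1-y_2|\ge c\quad\text{for }t\le t_0-t_1,\qquad
(\dot y_1-\dot y_2)\cdot e\ge c\quad\text{for }|t-t_0|\le t_1 .
\]
Up to time $t_0-t_1$ the planets therefore follow $y_1,y_2$ within $o_\delta(1)$. After that, and as long as $\dot z\cdot e\ge c/2$ and $z\cdot e\le-\sqrt s$, their mutual attraction changes their velocities by at most
\begin{equation}\label{eq:impulse}
Cs^\alpha\int_0^\infty(\sqrt s+ct/2)^{-1-\alpha}dt\le Cs^{\alpha/2}\le C\mu^{1/2}.
\end{equation}
So they keep following $y_1,y_2$ until they cross $z\cdot e=-\sqrt s$. The crossing is transversal and occurs at time $t_0+O(1/D)$. Near $t_0$,
\[
y_1(t)-y_2(t)=(t-t_0)\big(\dot y_1(t_0)-\dot y_2(t_0+\tau_j)\big)+\tau_j\,\dot y_2(t_0+\tau_j)+O\big((t-t_0)^2+\tau_j^2\big).
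\]
This gives \eqref{eq:imp}. The translation in Step 4 is thus $o(1)$. After it, $|z|=\sqrt s(1+o(1))$ and $\dot z=v_1-v_2+o(1)$.

\medskip
{\em The close encounter.} The accelerations given to the two planets by all the other bodies differ by $O(|z|)$. Put $z=s\zeta$ and divide time by $s$. Then
\[
\zeta''=-G_{\lambda s}(\zeta)+O(s^2|\zeta|),
\]
and initially $|\zeta|\sim s^{-1/2}$ and $\zeta\wedge\zeta'=\beta(|v_1-v_2|,\theta)$. While $|\zeta|=O(s^{-1/2})$, and for a time $O(s^{-1/2})$, the last term changes the velocity by $O(s)$ and the angular momentum by $O(s^{1/2})$.

Fix a large $K$. On the incoming and outgoing legs with $|\zeta|\ge K$, the velocity changes by $O(K^{-\alpha})+o_\delta(1)$. In $|\zeta|\le K$, the motion is $o_\delta(1)$--close to a solution of \eqref{eq:central}, which avoids the origin because $\beta\ne0$. Since $K$ is arbitrary, Lemma~\ref{le:scatt} shows that the relative velocity turns through $\theta+o(1)$ and keeps its modulus up to $o(1)$. Meanwhile the velocity of the centre of mass of the pair changes by $O(\sqrt s)$. The two masses have ratio $1+O(\delta)$. By Proposition~\ref{prop:model}(a), the planets leave the close encounter with velocities $v_1'+o(1)$ and $v_2'+o(1)$.

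\medskip
{\em The departure.} As the planets separate, \eqref{eq:impulse} applies again. Afterwards they stay apart, by Proposition~\ref{prop:model}(c). So, up to the beginning of the flight, they follow within $o_\delta(1)$ the solutions of \eqref{eq:central} through their states at the end of the close encounter. The bounded solution has elements $(E_j,\eta_j)+o(1)$. The unbounded one has energy $H+E-E_j+o(1)=|\bar E+E_j|+o(1)$, and it escapes with polar angle $\vartheta_j+o(1)$.
\end{proof}

\begin{lemma}\label{le:flight}
The flight is free of collisions, and its duration is
\begin{equation}\label{eq:duration}
\Lambda_j\big((2|\bar E+E_j|)^{-1/2}+o(1)\big).
\end{equation}
During the flight, the velocity of the messenger and the elements of the satellites change by $o(1)$. Moreover
\begin{equation}\label{eq:ratios}
L_{j+1}/L_j=1+O(\mu^{2/3}),\qquad V_{j+1}/V_j=1+\tfrac\alpha2\mu^{1/4}(1+o(1)),
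\end{equation}
and {\rm(A1)--(A3)} hold at the start of stage $j+1$, with $\omega=\vartheta_j+o(1)$.
\end{lemma}

\begin{proof}
Consider the maximal part of the flight on which three conditions hold: the speeds of the suns are at most $2\mu^{2/3}$; the velocity of the messenger differs from \eqref{eq:exit} by at most a small constant; and the elements of the satellites lie in a fixed small neighborhood of $\mathcal W_{3a}$. We improve each of these bounds.

The messenger recedes from $A$ at a rate at least $c$, so the time is $O(\Lambda_j)$. Its distance from $B$ is at least the distance between the suns minus its distance from $A$. This lower bound decreases at a rate at least $c$, and it is at least $cD$ until the flight ends. Hence, if $d(t)$ is the distance from the messenger to the nearest sun or satellite,
\[
\int d^{-1-\alpha}dt\le CD^{-\alpha}.
\]
By \eqref{eq:force}, the velocity of the messenger changes by at most $C(D^{-\alpha}+\lambda_j^\alpha L_j)=o(1)$.

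The velocity of the centre of mass of a sun and its satellite changes by at most
\[
C(\Lambda_j^{-\alpha}+\lambda_j^\alpha L_j+\mu)\le C\mu,
\]
and it differs from the velocity of the sun by $O(\mu)$. Including Lemma~\ref{le:enc}, the speeds of the suns stay below $\mu^{2/3}+C_D\mu$.

The motion of a satellite relative to its sun is a two--body motion perturbed by tidal terms of size at most
\[
C(\Lambda_j^{-2-\alpha}+\lambda_j^{2+\alpha}+\mu\, d^{-2-\alpha}).
\]
Their integral over the flight is $O(\mu)$. So the exact two--body energy and angular momentum change by $O(\mu)$. These differ from the elements by $o_\delta(1)$.

Thus the three conditions hold until the messenger reaches $\mathcal C_{j+1}$, which it crosses transversally. Formula \eqref{eq:duration} and the first part of \eqref{eq:ratios} follow, and the axis joining the suns turns by $O(\mu^{2/3})$. The second part of \eqref{eq:ratios} follows from \eqref{eq:units}. For small $\mu$ it gives
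\[
(\mu^{2/3}+C_D\mu)V_j\le\mu^{2/3}V_{j+1},
\]
so (A1) holds. The change of units alters the elements by $o_\delta(1)$, which gives (A2). Finally, the messenger has moved with almost constant velocity from a point at distance $o(\Lambda_j)$ from $A$. Since the two suns now exchange names, this gives (A3) and the value of $\omega$.
\end{proof}

The errors do not accumulate from stage to stage. Indeed, $g$ and $\theta$ are computed from the \emph{actual} incoming elements, the speed of the messenger is reset in Step 2, and an error in its direction only rotates the encounter. So the errors in the new elements, and the errors $o(1)$ in (A3), are produced within one stage, and a satellite is used two stages after its capture. By induction, for $D$ large and then $\delta$ small, all stages are defined for all controls.

\begin{proposition}\label{prop:defects}
The broken solution is free of collisions and has finite total duration. Each of the quantities $\Zaim_j,\Zimp_j,\Zrad_j,\Zang_j$ is a continuous function of finitely many controls. Besides \eqref{eq:imp}, we have for every $j$
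\begin{equation}\label{eq:aim}
\Zaim_{j+1}=-\sin\vartheta_j+o(1),
\end{equation}
and for every exchange stage $j$
\begin{equation}\label{eq:phases}
\Zrad_{j+2}=Q_j-Q_*+o(1),\qquad \Zang_{j+2}=\Phi(\eta_j)-\Phi_*+o(1),
\end{equation}
where
\[
Q_j=\frac{|E_j|^{1/\alpha+1/2}}{P_0(\eta_j)}\bigg(\frac1{\sqrt{2|E_{j-1}+E_j|}}+\frac1{\sqrt{2|E_j+E_{j+1}|}}\bigg).
\]
\end{proposition}

\begin{proof}
The total duration is at most $C\sum L_j/V_j$, which is finite by \eqref{eq:scale}. All stopping times are transversal crossings and all jumps are continuous, which gives continuity. Formula \eqref{eq:aim} follows from Lemmata~\ref{le:entry} and~\ref{le:flight}.

The satellite captured at stage $j$ undergoes no jump before Step 3 of stage $j+2$. Its life consists of two flights and of intervals of length $O(D)$. At each stage $i$ we have $\bar E=E_{i-1}+o(1)$. By \eqref{eq:duration}, \eqref{eq:ratios} and \eqref{eq:period}, its life therefore lasts $\Lambda_j(Q_j+o(1))$ periods of the orbit with elements $(E_j,\eta_j)$.

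Leave out an initial time $O(D)$. From then on, its elements are $(E_j,\eta_j)+o(1)$, and its relative acceleration is that of \eqref{eq:central} up to $o_\delta(1)$. In each period, $u$ thus increases by $1+o(1)$ and $\varphi$ by $\Phi(\eta_j)+o(1)$. The initial time, and the values $u^*$ and $\varphi^*$, contribute $O(D)=o(\Lambda_j)$. Since $\Lambda_{j+2}=\gamma^2\Lambda_j$, we obtain \eqref{eq:phases}.
\end{proof}

%===========================
\section{Existence of non--collision singularities}\label{sec:exist}
%===========================
\subsection{Removal of the jumps}

We use the Poincar\'e--Miranda Theorem \cite{miranda}: a continuous map from a box in $\RR^k$ to $\RR^k$ has a zero if, for each $i$, its $i$th component has opposite signs on the two faces orthogonal to the $i$th axis.

\begin{proposition}\label{prop:true}
For $D$ large and then $\delta$ small, there are controls for which the broken solution has no jumps after Step 2 of stage $3$. From then on its energy is $h$.
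\end{proposition}

\begin{proof}
We pair each control with one equation:
\[
\tau_j\leftrightarrow\Zimp_j,\qquad
\rho_j\text{ or }g_j\leftrightarrow\Zaim_{j+1},\qquad
E_j\leftrightarrow\Zrad_{j+2},\qquad
\eta_j\leftrightarrow\Zang_{j+2}.
\]
We claim that each quantity has opposite signs at the two ends of the range of its control, whatever the values of the other controls.

For $\tau_j$, this follows from \eqref{eq:imp} and Proposition~\ref{prop:model}(b). For $\rho_j$ and $g_j$, it follows from \eqref{eq:aim} with Proposition~\ref{prop:model}(d) or \eqref{eq:mirror}. For $\eta_j$, it follows from \eqref{eq:phases} and \eqref{eq:windows}. For $E_j$, note that $|E_j+E_{j\pm1}|$ always lies between $(1-a)H_*$ and $(1+a)H_*$. By \eqref{eq:windows},
\[
\begin{aligned}
|E_j|=(1+a)\eps&\quad\Longrightarrow\quad Q_j\ge(1+a)^{1/\alpha}\frac{P_0(\eta_*)}{P_0(\eta_j)}\,Q_*>Q_*,\\
|E_j|=(1-a)\eps&\quad\Longrightarrow\quad Q_j\le(1-a)^{1/\alpha}\frac{P_0(\eta_*)}{P_0(\eta_j)}\,Q_*<Q_* .
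\end{aligned}
\]
By compactness, all these inequalities hold with margins independent of $j$, $D$ and $\delta$. They therefore dominate the errors $o(1)$, and the claim is proved.

Fix $J$, and freeze the controls of the stages after the $J$th. The Poincar\'e--Miranda Theorem solves the equations paired with the controls of the first $J$ stages. Let $J\to\infty$, and extract a subsequence along which every control converges. By continuity, the limit solves all the equations.

For these controls, Steps 1, 3 and 4 change nothing from stage $3$ on. After Step 2 of stage $3$ the energy is $h$. It is then conserved, so every later Step 2 changes nothing either.
\end{proof}

We now have a collisionless solution of the system with modified spectators, on a finite interval $[\bar t,t^*)$. For the rest of this section we use physical units. Let $T_j$ be the time at which stage $j$ starts.

\subsection{Escape to infinity}

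\begin{lemma}\label{le:escape}
The moment of inertia $I$ of the suns and planets about their centre of mass tends to $+\infty$ as $t\to t^*$.
\end{lemma}

\begin{proof}
Here the constants may depend on the solution. The velocities of the spectators, and that of the centre of mass, are bounded. During stage $j$, the Lagrange--Jacobi identity and conservation of energy give
\[
\tfrac12\ddot I=\sum m_im_k\big(2f(r_{ik})-r_{ik}F(r_{ik})\big)+O\big((j+1)(1+\mu^{1/2})^j\big).
\]
The sum is over pairs of suns and planets, and $r_{ik}$ is their distance. Since $\alpha<2$, we have $2f(r)-rF(r)\ge cr^{-\alpha}-C(1+r)$. Some planet is always within $C\lambda_j$ of a sun. So, by \eqref{eq:scale}, $\ddot I\ge cV_j^2$ for large $j$.

Stage $j$ lasts at least $cL_j/V_j$, and $L_jV_j\to+\infty$. Hence $\dot I(T_{j+1})\ge cL_jV_j$ for large $j$. Consequently
\[
I(T_{j+2})-I(T_{j+1})\ge cL_{j+1}^2\ge cI(T_{j+1}).
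\]
Thus $I$ is eventually increasing, and $I(T_j)$ grows geometrically.
\end{proof}

\subsection{The spectators}

\begin{lemma}\label{le:spect}
For small $\delta$, each spectator stays at distance greater than $1$ from all the other bodies.
\end{lemma}

\begin{proof}
Here the constants may depend on $D$. Let $\mathcal J$ be the angular momentum of the suns and planets about their centre of mass. At time $\bar t$ we have $|\mathcal J|\le C\mu^{2/3}V_3$, by (A1). During stage $j$ we have $|\dot{\mathcal J}|\le CL_j$, so by \eqref{eq:scale} this bound on $\mathcal J$ persists.

Consider the flight of stage $j$, and let $T$ be its duration. Let $X$ be the position of the messenger, and let $X_A,X_B$ be the centres of mass of the two suns with their satellites. At time $t$ from the nearer end of the flight, the accelerations of these three points are at most $C((\lambda_j+V_jt)^{-1-\alpha}+1)$. We integrate twice from the middle of the flight. The three points then differ from their tangent uniform motions $\bar X,\bar X_A,\bar X_B$ by at most $C\nu_jL_j$, where
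\[
\nu_j=\Lambda_j^{-\alpha}+\Lambda_j^{-1}+L_jV_j^{-2}.
\]
Let $\xi$ be the value of $\bar X_B-\bar X_A$ at the end of the flight, and let $\dot\xi$ be its constant derivative. The messenger starts near $A$ and ends near $B$. So at the end of the flight
\[
\bar X-\bar X_B=O(\nu_jL_j),\qquad \frac d{dt}(\bar X-\bar X_A)=\frac\xi T+O(\nu_jV_j).
\]
The angular momentum of the three uniform motions about their centre of mass is constant. It equals $\mathcal J+O(\lambda_jV_j)$, with $\mathcal J$ taken at the middle of the flight. Write it as a sum over the three pairs, and evaluate it at the end of the flight. The two pairs containing the messenger contribute $O(\nu_jL_jV_j)$. Hence
\[
|\xi\wedge\dot\xi|\le C\kappa_jL_jV_j,\qquad \kappa_j=\nu_j+\frac{\mu^{2/3}V_3}{L_jV_j}.
\]
It follows that during the flight the line joining the suns turns by at most $C\kappa_j$, and the planets stay within $C\kappa_jL_j$ of it. The same is true before the flight, since that part of the stage lasts $O(\lambda_j/V_j)$.

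By \eqref{eq:ratios}, both $L_jV_j$ and $V_j/L_j$ grow by a factor at least $1+c\mu^{1/4}$ at each stage. With \eqref{eq:scale}, this shows that $\sum\kappa_j$ and $\sup\kappa_jL_j$ are $O(\mu^{5/12})$. The centre of mass of the suns and planets has speed at most $C\mu^{2/3}V_3$, so it too moves by $O(\mu^{5/12})$. During the first two stages the suns move by $O(\mu^{2/3})$. For small $\delta$, the suns and planets therefore stay in the region
\[
\{(x,y)\in\RR^2:\ |y|\le(1+|x|)/10\}.
\]
The spectators stay close to $(0,3),(0,6),\dots$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{le:spect}, the solution of Proposition~\ref{prop:true} solves the original system \eqref{eq:DS} and has energy $h$. It is free of collisions on the finite interval $[\bar t,t^*)$. By Lemma~\ref{le:escape}, its moment of inertia tends to $+\infty$.
\end{proof}

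%===========================
\section{Examples and further remarks}
%===========================

\begin{example}[Homogeneous potentials]
For $f(r)=r^{-\alpha}/\alpha$ with $0<\alpha<2$, three bodies cannot have a non--collision singularity (this is Painlev\'e's theorem; see \cite[Section 2]{quaschner} for general $\alpha$). So for $1<\alpha<2$ such singularities exist, for suitable masses, if and only if $n\ge4$. Since a plane is invariant, the same holds in $\RR^d$ for every $d\ge2$. In particular, the null sets in the four--body improbability theorems are not empty for these exponents and masses.
\end{example}

\begin{example}[Quasi--homogeneous potentials]
The force $F(r)=r^{-1-\alpha}+cr^{-1-\alpha'}$ satisfies (F1) and (F2) for $0\le\alpha'<\alpha<2$ and every real $c$. The case $\alpha'=0$ is a logarithmic correction. After a change of the unit of time, this family contains Newton's potential plus an arbitrarily small attracting term of degree $-\alpha$, with $1<\alpha<2$. Four bodies suffice for that potential.
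\end{example}

\begin{example}[Screened and finite range forces]
The theorem applies to $f(r)=e^{-r}r^{-\alpha}/\alpha$, and to forces which vanish for $r\ge1$. Escape in finite time thus needs no interaction at long range.
\end{example}

\begin{remark}
The argument does not cover $\alpha=1$, and it fails there in two places: the meeting point in Proposition~\ref{prop:model} moves to the pericentre, and \eqref{eq:bertrand} is false. For that exponent we rely on the literature. Nor does the argument cover the purely logarithmic potential of \cite{BFT}, for which $\chi=0$. We do not know whether that potential has non--collision singularities.
\end{remark}

\begin{remark}
For $0<\alpha<1$, the least number of bodies is either four or five, and we cannot decide which. Our four--body solutions use a sun without satellite to reverse the messenger, and this requires $\chi>\pi$. The theorem also needs two or three small and nearly equal masses, and it says nothing about the measure of the singular set.
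\end{remark}

\end{document}
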